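\documentclass{elsart}

\usepackage{amsmath,amssymb}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}

\begin{document}
\begin{frontmatter}

\title{Negative solutions to the monomial Noether problem over the complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide stable rationality for all monomial actions of $C_2\times C_2$
over $\C$, in every dimension and for every choice of coefficients.
We settle Noether's problem for the five groups of order 64 which were left open.
We also prove that all multiplicative invariant fields of a finite group
are retract rational over $\C$ if and only if its Sylow subgroups are cyclic.
The new negative solutions have trivial unramified Brauer group.
They are detected by two tests derived from topological $K$-theory.
\end{abstract}

\end{frontmatter}

\section{Introduction}

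Let a finite group $G\subset GL(n,\Z)$ act on $K(x_1,\ldots,x_n)$ by
$K$-automorphisms
$$\sigma(x_j)=c_{\sigma,j}\prod_{i=1}^n x_i^{a_{ij}},\qquad
\sigma=(a_{ij})\in G,\quad c_{\sigma,j}\in K^\times .$$
The monomial Noether problem asks:
{\it is the fixed field rational over $K$?}
Write $M$ for the $G$-lattice $\Z^n$.
The monomials form an extension of $M$ by $K^\times$, with class
$\alpha\in\Ext^1_G(M,K^\times)$, and we denote the fixed field by
$K_\alpha(M)^G$.
If $\alpha=0$, the action is purely monomial and we write $K(M)^G$.
For a finite group $\Gamma$, $K(\Gamma)$ is the fixed field of the regular
representation.

A function field is retract rational if some model of it is a retract of an
open subset of an affine space \cite{Saltman84}.
Stably rational fields have this property, and it depends only on the stable
isomorphism class of the field.

In dimension three, Yamasaki \cite{Yamasaki} determined the coefficients for
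which eight groups give negative solutions.
These solutions come from the arithmetic of $K$.
Over $\C$ every three-dimensional problem is affirmative
\cite{HajjaKang,HKiY}.

In higher dimensions there are negative solutions over $\C$, found by means of
the unramified Brauer group \cite{Saltman87,HKaY}.
The reach of this method is known.
By Barge \cite{Barge}, the unramified Brauer group of $\C(M)^G$ vanishes for all
$M$ if and only if every Sylow subgroup of $G$ is abelian on at most two
generators.
For cyclic Sylow subgroups, $\C(M)^G$ is retract rational \cite{Kang}.
This leaves a gap, whose smallest case is $G=C_2\times C_2$.

The same gap appears in Noether's problem for groups of order 64.
Chu, Hu, Kang and Kunyavskii \cite{CHKK} showed that nine of these groups have
non-trivial unramified Brauer group.
They proved rationality for all the others except five,
which they left undecided.

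We prove three results.
\begin{enumerate}
\item For each of the five groups, $\C(\Gamma)$ is not retract rational
(Theorem \ref{64}).
\item For $G=C_2\times C_2$, there is an explicit necessary and sufficient
condition on $M$ and $\alpha$ for $\C_\alpha(M)^G$ to be stably rational
(Theorem \ref{klein}).
\item $\C(M)^G$ is retract rational for all $M$ if and only if all Sylow
subgroups of $G$ are cyclic (Theorem \ref{sylow}).
\end{enumerate}
The last condition is the one found by Endo and Miyata \cite{EM} for algebraic
tori over non-closed fields.
We do not decide stable rationality when the Sylow subgroups are cyclic.

The two tests are given in \S\ref{tests}.
They concern commuting pairs of group elements.
We claim no novelty for that point of view, which goes back to Bogomolov
\cite{Bogomolov}.
The second test splits a ramification locus into pieces, an idea of Artin and
Mumford \cite{AM}.
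Generalized cohomology theories were used to study algebraic cycles and
coniveau by Totaro \cite{Totaro} and by Benoist and Ottem \cite{BO},
following Atiyah and Hirzebruch.
Birational invariants built from connective $K$-theory are studied in
\cite{Higher}.

\section{Two tests using commuting pairs} \label{tests}

Let $\Gamma$ be a finite group and $Z(g)$ the centralizer of $g\in\Gamma$.
A commuting pair $(g,h)$ defines a map $S^1\times S^1\to B\Gamma$.
We denote its class by $\{g,h\}\in H_2(\Gamma,\Z)$.

A {\it pairing} on $\Gamma$ is a function $f$ from commuting pairs to an abelian
group $\Lambda$ with the following properties.
\begin{enumerate}
\item $f$ is invariant under simultaneous conjugation.
\item $f(g,\cdot):Z(g)\to\Lambda$ is a homomorphism for every $g$.
\item $f(g,g)=0$ and $f(h,g)=-f(g,h)$.
\end{enumerate}

\underline{\bf The pairing test}
\hfill\break
{\it Suppose that $\sum_j n_j\{g_j,h_j\}=0$ in $H_2(\Gamma,\Z)$, and that
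$\sum_j n_jf(g_j,h_j)\neq0$ for some pairing $f$.
Then $\C(\Gamma)$ is not retract rational.}

The proof needs two lemmas.
Let $KU_*$ be 2-periodic complex $K$-homology, with compact supports.
A compact spin$^c$ manifold $N$ has a fundamental class $[N]$ in both
$H_*(N,\partial N;\Z)$ and $KU_*(N,\partial N)$.
A morphism $i$ of smooth projective varieties has a Gysin map $i^!$ in both
theories, defined by Poincar\'e duality.
On fundamental classes, $i^!$ is given by transverse pull-back.

\begin{lem} \label{inj}
Let $X$ be a smooth projective retract rational variety over $\C$.
Let $u:N\to X$ be a continuous map from a closed spin$^c$ 3-manifold.
If $u_*[N]=0$ in $KU_1(X)$, then $u_*[N]=0$ in $H_3(X,\Z)$.
\end{lem}

\begin{pf}
For a finite complex $Y$, the fundamental classes of loops define a map
$H_1(Y,\Z)\to KU_1(Y)$. This map is injective.
Indeed, a non-zero class of $H_1(Y,\Z)$ stays non-zero under some map
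$Y\to B(\Z/m)$.
The Atiyah--Hirzebruch spectral sequence for $\widetilde{KU}_*(B(\Z/m))$
is concentrated in odd total degree, so it degenerates.

By \cite[\S1]{CTP}, the diagonal of $X$ decomposes in the Chow group as
$$\Delta=[X\times\{x\}]+\sum_a m_a[Z_a],$$
where no $Z_a$ dominates the first factor.
Let $i_a:D_a\to X$ be a resolution of the first projection of $Z_a$, and let
$c_a\geq1$ be its codimension.
Choose a resolution of $Z_a$ on which the first projection lifts to a morphism
$p_a$ to $D_a$. Let $q_a$ be the second projection.
For $y=u_*[N]\in H_3(X,\Z)$ we get
$$y=\sum_a m_a\,q_{a*}\,p_a^!\,i_a^!\,y,\qquad i_a^!y\in H_{3-2c_a}(D_a,\Z).$$

If $c_a\geq2$, then $i_a^!y=0$.
If $c_a=1$, deform $u$ to a smooth map transverse to $i_a$.
The closed oriented 1-manifold $N\times_XD_a$ represents $i_a^!u_*[N]$
in both theories.
Its class in $KU_1(D_a)$ is zero, so its class in $H_1(D_a,\Z)$ is zero.
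Hence $y=0$.
\end{pf}

The next lemma is a well-known consequence of Atiyah's completion theorem.

\begin{lem} \label{atiyah}
For a finite group $\Gamma$, we have $\widetilde{KU}_0(B\Gamma)=0$, and
$KU_1(B\Gamma)$ is generated by the images of $KU_1(BA)$ for cyclic subgroups
$A\subset\Gamma$.
\end{lem}

\begin{pf}
By the transfer to Sylow subgroups, we may assume that $\Gamma$ is a $p$-group.
The groups $\widetilde{KU}_i(B\Gamma)$ are torsion.
So the universal coefficient theorem \cite{Yosimura} gives natural isomorphisms
$$\widetilde{KU}{}^{i+1}(B\Gamma)\simeq
\Hom(\widetilde{KU}_i(B\Gamma),\mathbb{Q}/\Z).$$
By \cite{Atiyah}, $KU^1(B\Gamma)=0$ and
$\widetilde{KU}{}^0(B\Gamma)=I\otimes\Z_p$, where $I$ is the augmentation ideal
of the representation ring.
A character is determined by its restrictions to cyclic subgroups, so
restriction to these subgroups is injective on $I\otimes\Z_p$.
Both assertions follow by duality.
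\end{pf}

We now prove the pairing test.
We construct a 3-manifold in a smooth projective model, whose class is zero in
$K$-homology and non-zero in ordinary homology.

Repeating and reversing pairs, we may write the relation as
$\sum_{j=1}^m\{g_j,h_j\}=0$. We may discard the pairs with $g_j=1$.
Put $A_j=\langle g_j,h_j\rangle$ for $j\leq m$, and let $A_{m+1},\ldots,A_l$ be
all the cyclic subgroups of $\Gamma$.
For a map $Y'\to Y$, we write $KU_*(Y,Y')$ for the relative groups defined by
its mapping cylinder.

{\it Step 1. The 3-manifold.}
Let $W_r=\C[\Gamma]^r$, and let $W_r^\circ$ be the open subset where $\Gamma$
acts freely. Its complement has codimension at least $r$.
So $E=\bigcup_rW_r^\circ$ is weakly contractible, and we take
$B\Gamma=E/\Gamma$ and $BA_j=E/A_j$.

For $j\leq m$, map the torus $T_j=S^1\times S^1$ to $BA_j$ with monodromy
$(g_j,h_j)$.
Oriented bordism agrees with homology in degree 2.
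Hence $\coprod T_j\to B\Gamma$ extends to a compact oriented 3-manifold $N_0$
with boundary $\coprod T_j$.
Attach solid tori $S_j=D^2\times S^1$ along the $T_j$ to get a closed oriented
3-manifold $N$, and give $N$ a spin$^c$ structure.

Let $\nu\in KU_1(B\Gamma,\coprod_{j\leq l}BA_j)$ be the image of $[N_0]$.
By Lemma \ref{atiyah}, the boundary map
$$KU_1\Big(B\Gamma,\coprod_{j\leq l} BA_j\Big)\longrightarrow
\bigoplus_{j\leq l}KU_0(BA_j)=\bigoplus_{j\leq l}KU_0(\mathrm{point})$$
is injective.
It kills $\nu$, because each $T_j$ bounds the spin$^c$ manifold $S_j$.
Thus $\nu=0$.

Homology commutes with direct limits.
So we can fix $r\geq2$ such that, with $W=W_r$, $U=W_r^\circ/\Gamma$ and
$U_j=W_r^\circ/A_j$, we have maps $N_0\to U$ and $T_j\to U_j$, and
\begin{equation} \label{nu}
\nu=0\quad\mbox{in}\quad KU_1\Big(U,\coprod_{j\leq l}U_j\Big).
\end{equation}

{\it Step 2. Compactifications.}
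Diagonalize the action of the abelian group $A_j$ on $W$.
Then $W/A_j$ is a toric variety, whose cocharacter lattice $L_j$ contains
$\Z^{\dim W}$ with quotient $A_j$.
For $j\leq m$, choose a primitive vector $e_j\in L_j$ over $g_j$.
This is possible, because $A_j$ acts trivially on one coordinate of $W$ and we
can make that coordinate of $e_j$ equal to 1.

There is a smooth projective toric variety $Y_j$ which contains $U_j$ as an
open subset and, for $j\leq m$, has a divisor $R_j$ corresponding to $e_j$.
To obtain it, subdivide the fan of $\mathbb{P}(W\oplus\C)/A_j$ at $e_j$ if
$j\leq m$, and resolve the singularities.
The cones of the locus where $A_j$ acts freely are smooth, and they do not
contain $e_j$ since $g_j\neq1$. So they can be left unchanged.

The valuation of $R_j$ ramifies in $\C(W)$.
Its restriction to $\C(U)$ is therefore a divisorial valuation with no center on
$U$.
Choose a smooth projective variety $X\supset U$ such that $D=X\setminus U$ is a
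simple normal crossing divisor and each $R_j$ dominates a component of $D$.

Let $Y_j^\circ$ be the domain of definition of $Y_j\dashrightarrow X$.
It contains $U_j$ and the generic point of every divisor of $Y_j$.
We claim that
\begin{equation} \label{zero}
KU_1(Y_j^\circ)\longrightarrow KU_1(X)\quad\mbox{is zero.}
\end{equation}
Resolve the indeterminacy by $b:Y_j'\to Y_j$, an isomorphism over $Y_j^\circ$.
The map in (\ref{zero}) factors as
$$KU_1(Y_j^\circ)\longrightarrow KU_1(Y_j)\stackrel{b^!}{\longrightarrow}
KU_1(Y_j')\longrightarrow KU_1(X).$$
A smooth projective toric variety has no odd integral homology.
So $KU_1(Y_j)=0$, and (\ref{zero}) follows.

{\it Step 3. The class in $K$-homology.}
Let $j\leq m$.
Choose a dense Zariski open subset $R_j^*$ of the open orbit of $R_j$ with the
following properties: it lies in $Y_j^\circ$, it maps to the smooth locus of
$D$, and it has a punctured tubular neighborhood contained in $U_j$.
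The fundamental group of this punctured neighborhood maps onto $L_j$, hence onto
$A_j$, and the meridian goes to $g_j$.

Take a loop in the punctured neighborhood with monodromy $h_j$.
The normal discs through its points define a map $S_j\to Y_j^\circ$.
The boundary lies in $U_j$ and has monodromy $(g_j,h_j)$.
Since $W_r^\circ$ is 2-connected, this boundary is homotopic in $U_j$ to the map
$T_j\to U_j$ of Step 1.
Inserting the homotopy as a collar of $S_j$, we obtain $u:N\to X$, which sends
$N_0$ to $U$ and each $S_j$ through $Y_j^\circ$.

The image of $u_*[N]$ in $KU_1(X,\coprod Y_j^\circ)$ is the image of $\nu$,
which is zero by (\ref{nu}).
So $u_*[N]$ comes from $\bigoplus KU_1(Y_j^\circ)$.
By (\ref{zero}), $u_*[N]=0$ in $KU_1(X)$.

{\it Step 4. The class in ordinary homology.}
We use $f$ to define a homomorphism $\theta:H_3(X,U;\Z)\to\Lambda$.
Let $\Sigma$ be the singular locus of $D$, let $X^\circ=X\setminus\Sigma$, and
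let $D_i^\circ$ be the components of $D\setminus\Sigma$.
The Thom isomorphism gives
$$H_3(X^\circ,U;\Z)=\bigoplus_iH_1(D_i^\circ,\Z).$$

Consider the punctured tubular neighborhood of $D_i^\circ$.
The meridian is central in its fundamental group.
If $\gamma_i\in\Gamma$ is the monodromy of the meridian, the whole monodromy
therefore lies in $Z(\gamma_i)$.
Composing with $f(\gamma_i,\cdot)$ gives a homomorphism which kills the
meridian. It descends to $H_1(D_i^\circ,\Z)$, and it is independent of base
points by conjugation invariance.
This defines $\theta$ on $H_3(X^\circ,U;\Z)$.

Since $\Sigma$ has complex codimension 2, we have $H_3(X,X^\circ;\Z)=0$, and
$H_4(X,X^\circ;\Z)$ is generated by small bidiscs transverse to $\Sigma$ at
general points.
The boundary of such a bidisc consists of two solid tori.
If the two meridians have monodromies $\gamma$ and $\gamma'$, the value of
$\theta$ on this boundary is
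$$f(\gamma,\gamma')+f(\gamma',\gamma)=0.$$
Hence $\theta$ descends to $H_3(X,U;\Z)$.

The solid torus $S_j$ meets $D$ only along its core, which lies in some
$D_i^\circ$. Let $e\geq1$ be the multiplicity of intersection.
With suitable base points, $g_j=\gamma_i^e$ and $h_j\in Z(\gamma_i)$.
So $\theta(S_j)=e\,f(\gamma_i,h_j)=f(g_j,h_j)$, and
$$\theta(u_*[N])=\pm\sum_{j=1}^mf(g_j,h_j)\neq0 .$$
Thus $u_*[N]\neq0$ in $H_3(X,\Z)$.

By Lemma \ref{inj}, $X$ is not retract rational.
By the no-name lemma, $\C(X)=\C(W)^\Gamma$ is rational over $\C(\Gamma)$.
This proves the pairing test.

In applications we use the following form, which needs only a pairing that is
easy to write down.

\underline{\bf The line test}
\hfill\break
{\it Let $f$ be a pairing with values in an $\F_p$-vector space, such that
$f(g,Z(g))$ has dimension at most one for every $g$.
Let $\sum_jn_j\{g_j,h_j\}=0$ in $H_2(\Gamma,\Z)$.
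Suppose that, for some one-dimensional subspace $\ell$,
$$\sum_{f(g_j,h_j)\in\ell}n_jf(g_j,h_j)\neq0 .$$
Then $\C(\Gamma)$ is not retract rational.}

To see this, put $f_\ell(g,h)=f(g,h)$ if $f(g,h)\in\ell$, and $f_\ell(g,h)=0$
otherwise.
For each $g$, the function $f_\ell(g,\cdot)$ is either $f(g,\cdot)$ or zero.
So $f_\ell$ is a pairing, and the pairing test applies.

\section{The groups of order 64}

Let $G(i)$ be the $i$-th group of order 64 in the GAP library.
By \cite{CHKK}, the unramified Brauer group of $\C(G(i))$ is non-zero exactly for
$$i=149,\ 150,\ 151,\ 170,\ 171,\ 172,\ 177,\ 178,\ 182,$$
and $\C(G(i))$ is rational for all other $i$ outside the range
$241\leq i\leq245$.

The five remaining groups form one isoclinism family (see \cite{Hoshi}).
So their fields are stably isomorphic by \cite{BB}.
The group $G(242)$ is the group $U_3(\F_4)$ of upper unitriangular $3\times3$
matrices over $\F_4$.

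\begin{thm} \label{64}
For $241\leq i\leq245$, the field $\C(G(i))$ is not retract rational.
Hence Noether's problem over $\C$ is negative for exactly fourteen groups of
order 64.
\end{thm}

\begin{pf}
It is enough to treat $\Gamma=U_3(\F_4)$.
Let $Z$ be its center, and write $\bar g$ for the image of $g$ in
$\bar\Gamma=\Gamma/Z=\F_4^2$.
Two elements commute if and only if their images are linearly dependent over
$\F_4$. Consider the pairing
$$f(g,h)=\bar g\wedge\bar h\in{\textstyle\bigwedge^2_{\F_2}}\bar\Gamma
=H_2(\bar\Gamma,\Z).$$
Let $\omega\in\F_4\setminus\F_2$ and put $q(v)=v\wedge\omega v$.
Then $f(g,Z(g))$ is spanned by $q(\bar g)$.

Let $v_1,\ldots,v_5$ span the five $\F_4$-lines of $\bar\Gamma$.
The elements $q(v_j)$ are non-zero and distinct, since they are the Pl\"ucker
vectors of distinct $\F_2$-planes.
The map $q$ is constant on the three non-zero vectors of each line.
It is a polynomial map of degree 2 on $\F_2^4$, so its values add up to zero.
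Therefore
$$\sum_{j=1}^5q(v_j)=\sum_{v\in\bar\Gamma}q(v)=0 .$$

Choose $g_j,h_j\in\Gamma$ over $v_j,\omega v_j$.
Then $\sum_j\{g_j,h_j\}$ maps to zero in $H_2(\bar\Gamma,\Z)$.
We use Ganea's exact sequence \cite{Ganea}
$$Z\otimes\Gamma^{\mathrm{ab}}\longrightarrow H_2(\Gamma,\Z)
\longrightarrow H_2(\bar\Gamma,\Z),$$
whose first map is $z\otimes g\mapsto\{z,g\}$. It gives a relation
$$\sum_{j=1}^5\{g_j,h_j\}+\sum_k\{z_k,g_k'\}=0,\qquad z_k\in Z .$$
We have $f(z_k,g_k')=0$.
So exactly one term has a non-zero value in the line spanned by $q(v_1)$,
and the line test applies.
\end{pf}

\section{The group $C_2\times C_2$}

We first recall how Noether's problem gives rise to monomial actions.
Write $\hat A=\Hom(A,\C^\times)$.

\begin{lem} \label{mono}
Let $A$ be an abelian normal subgroup of a finite group $\Gamma$, and put
$G=\Gamma/A$. Then $\C(\Gamma)=\C_\alpha(M)^G$ for a faithful $G$-lattice $M$
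such that $H^2(H,M)\simeq H^1(H,\hat A)$ for all $H\subset G$, compatibly with
restriction. If $\Gamma=A\rtimes G$, then $\alpha=0$.
\end{lem}

\begin{pf}
The regular representation is
$W=\bigoplus_{\chi\in\hat A}\mathrm{Ind}_A^\Gamma\chi$.
It has coordinates on which $A$ acts diagonally and which $G$ permutes freely up
to scalars. For a semidirect product the scalars can be taken to be 1.
The field $\C(W)^A$ is generated by the monomials with exponents in
$M=\ker(\Z[G]^{|A|}\to\hat A)$.
The map to $\hat A$ is onto, and the long exact cohomology sequence gives the
isomorphisms.
\end{pf}

In the rest of this section $V=C_2\times C_2$, and $M$ is a faithful
$V$-lattice. Put
$$d(M)=\dim_{\F_2}\ker\Big(H^2(V,M)\longrightarrow
\prod_{|H|=2}H^2(H,M)\Big).$$
Choose a flasque resolution
$$0\longrightarrow M\longrightarrow P\longrightarrow\Phi\longrightarrow0 .$$
Thus $P$ is a permutation lattice and $\hat H^{-1}(H,\Phi)=0$ for all
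$H\subset V$.
We say that $\alpha\in\Ext^1_V(M,\C^\times)$ is {\it of linear type} if it comes
from $\Ext^1_V(P,\C^\times)$. For example, $\alpha=0$ is of linear type.
Lemma \ref{conic} shows that the choice of resolution does not matter.

Let $J$ be the dual of the augmentation ideal $I_V\subset\Z[V]$.
It has rank 3 and $d(J)=1$, and it has a flasque resolution
$0\to J\to\Z[V]^2\to\Phi_1\to0$.
We use the classification of flasque $V$-lattices due to Colliot-Th\'el\`ene and
Sansuc \cite{CTS} and Kunyavskii \cite{Kunyavskii}:
{\it up to permutation summands, $\Phi$ is isomorphic to $\Phi_1^{d(M)}$.}

Put $F=\C(a,b)$ and $L=F(\sqrt a,\sqrt b)$, and identify $Gal(L/F)$ with $V$.
Let $T_M$ be the $F$-torus with character lattice $M$.
By the classification, $T_M$ is stably $F$-birational to $T_J^{d(M)}$.
The field $L_\alpha(M)^V$ is the function field of a $T_M$-torsor $Y$.
It is rational over $\C_\alpha(M)^V$ by the no-name lemma.
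Let $Q$ be the conic $ax^2+by^2=z^2$ over $F$.

\begin{lem} \label{conic}
(1) If $\alpha$ is of linear type, then $Y(F)\neq\emptyset$.
Otherwise, for every field $F'\supset F$, we have $Y(F')\neq\emptyset$ if and
only if $Q(F')\neq\emptyset$.

(2) In Lemma \ref{mono} with $G=V$, the class $\alpha$ is of linear type if and
only if some abelian subgroup of $\Gamma$ maps onto $V$.
\end{lem}

\begin{pf}
(1) Put $L'=L\otimes_FF'$.
Then $Y(F')\neq\emptyset$ if and only if $\alpha$ vanishes in
$\Ext^1_V(M,L'^\times)$.
By Hilbert's Theorem 90, $\Ext^1_V(P,L'^\times)=0$.
So the condition is that the coboundary $\delta\alpha\in\Ext^2_V(\Phi,\C^\times)$
vanishes in $\Ext^2_V(\Phi,L'^\times)$.
Linear type means $\delta\alpha=0$, which gives the first assertion.

Adding a permutation lattice to $P$ and $\Phi$, we may assume that
$\Phi=\Phi_1^{d(M)}\oplus\bigoplus_i\Z[V/H_i]$. We have
$$\Ext^2_V(\Phi_1,\C^\times)=\Ext^1_V(J,\C^\times)=H^2(V,I_V)=H^1(V,\Z)=0 .$$
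The group $\Ext^2_V(\Z[V/H],\C^\times)=H^2(H,\C^\times)$ is zero for $H\neq V$.
For $H=V$ it has order 2, and its generator maps to the quaternion class
$(a,b)\in H^2(V,L'^\times)\subset\mathrm{Br}(F')$.
So a non-zero $\delta\alpha$ vanishes over $F'$ exactly when $(a,b)$ does.

(2) Here $Y$ is the twist by $L$ of an open subset of $W/A$.
It has an $F'$-point if and only if the homomorphism from the absolute Galois
group of $F'$ to $V$ lifts to $\Gamma$.
Indeed, the fiber of $W$ over a point gives a lift.
Conversely, the twist of $W$ by a lift is a vector space, whose rational points
are dense.

Take $F'=\C((a))((b))$.
Its absolute Galois group is $\hat\Z^2$ and maps onto $V$, and
$Q(F')=\emptyset$. Now (2) follows from (1).
\end{pf}

\begin{thm} \label{klein}
For a monomial action of $V=C_2\times C_2$ over $\C$, the following are
equivalent.
\begin{enumerate}
\item $\C_\alpha(M)^V$ is stably rational.
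\item $\C_\alpha(M)^V$ is retract rational.
\item Either $d(M)=0$, or $d(M)=1$ and $\alpha$ is of linear type.
\end{enumerate}
\end{thm}

\begin{pf}
Put $d=d(M)$, $E_d=F(T_J^d)$ and $E_d'=F(T_J^d\times Q)$.
If $\alpha$ is of linear type, then $Y\simeq T_M$, so $\C_\alpha(M)^V$ is stably
isomorphic to $E_d$.
Otherwise Lemma \ref{conic} (1) shows that $Y\times Q$ is birational both to
$Y\times\mathbb{P}^1$ and to $T_M\times Q$.
Then $\C_\alpha(M)^V$ is stably isomorphic to $E'_d$.

The fields $E_0$ and $E_0'$ are rational over $\C$; for $E_0'$, solve the
equation of $Q$ for $a$.
The field $E_1$ is rational over $\C(J)^V$, which is rational by the
three-dimensional theorem \cite{HajjaKang}.
So (3) implies (1). Clearly (1) implies (2).

It remains to show that $E_d$ for $d\geq2$ and $E_d'$ for $d\geq1$ are not
retract rational.
The extension $E_{d+1}/E_d$ is the function field of a torus, whose rational
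points are dense.
So the corresponding fibration has a rational section meeting any given dense
open subset.
It follows that $E_d$ is retract rational whenever $E_{d+1}$ is.
The same holds for $E_d'$. Thus it is enough to treat $E_2$ and $E_1'$.

{\it The field $E_2$.}
Write $U_3(\F_4)=A\rtimes V$ with $A=\F_4^2$ and $V=\F_4$.
We can identify $\hat A$ with $\F_4^2$ so that $t\in V$ acts by
$(v,w)\mapsto(v+tw,w)$.
For $t\neq0$, the kernel of the norm of $\langle t\rangle$ equals its image.
Hence $H^1(\langle t\rangle,\hat A)=0$.

A cocycle $t\mapsto(v_t,w_t)$ satisfies $tw_t=0$, so $w_t=0$.
The cocycles are therefore the 16 additive maps $t\mapsto v_t$.
The coboundaries are the 4 maps which are $\F_4$-linear.
By Lemma \ref{mono}, $\C(U_3(\F_4))$ is a purely monomial fixed field with $d=2$,
so it is stably isomorphic to $E_2$.
By Theorem \ref{64}, $E_2$ is not retract rational.

{\it The field $E_1'$.}
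Identify $V$ with $(\Z/8)^\times$.
A direct calculation gives $H^1(V,\Z/8)\simeq\Z/2$.
The generator $\beta$ is the cocycle with $\beta(5)=0$ and
$\beta(3)=\beta(7)=2$, and it is a coboundary on every subgroup of order 2.

Let $D_4$ be the dihedral group of order 8, with center $Z$ and $D_4/Z=V$.
Put $\Gamma=\Z/8\rtimes D_4$ and $A=\Z/8\times Z$.
Lemma \ref{mono} gives a lattice with $d=1$.
No abelian subgroup of $\Gamma$ maps onto $V$.
So $\C(\Gamma)$ is stably isomorphic to $E_1'$ by Lemma \ref{conic} (2).

The $V$-module $\Z/8$ is isomorphic to its character group.
Since $\Gamma$ is a semidirect product, we have natural injections
$$H^1(V,\Z/8)\longrightarrow H^1(D_4,\Z/8)\longrightarrow
H^2(\Gamma,\C^\times).$$
Every abelian subgroup of $\Gamma$ has cyclic image in $V$, so the image of
$\beta$ vanishes on it.
By Bogomolov's theorem \cite{Bogomolov}, such classes form the unramified Brauer
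group of $\C(\Gamma)$.
This group is non-zero, so $E_1'$ is not retract rational.
\end{pf}

By Lemmas \ref{mono} and \ref{conic} (2), the theorem can be restated for groups.

\begin{cor}
Let $A$ be an abelian normal subgroup of a finite group $\Gamma$ with
$\Gamma/A\simeq V$.
Let $S\subset H^1(V,\hat A)$ consist of the classes which vanish on all subgroups
of order 2.
Then $\C(\Gamma)$ is stably rational if $S=0$, or if $|S|=2$ and some abelian
subgroup of $\Gamma$ maps onto $V$.
In all other cases it is not retract rational.
\end{cor}

For an explicit negative solution, take $M=J\oplus J$.
Let $x_1x_2x_3x_4=y_1y_2y_3y_4=1$, and let $V$ permute the indices by $(12)(34)$
and $(13)(24)$.
The fields $\C(x_1,x_2,x_3)^V$ and $\C(y_1,y_2,y_3)^V$ are rational.
The field $\C(x_1,x_2,x_3,y_1,y_2,y_3)^V$ has trivial unramified Brauer group by
\cite{Barge}, but it is not retract rational.

\section{Groups with a non-cyclic Sylow subgroup}

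\begin{thm} \label{sylow}
For a finite group $G$, the following are equivalent.
\begin{enumerate}
\item All Sylow subgroups of $G$ are cyclic.
\item $\C(M)^G$ is retract rational for every faithful $G$-lattice $M$.
\item $\C(A\rtimes G)$ is retract rational for every finite $G$-module $A$.
\end{enumerate}
\end{thm}

\begin{pf}
That (1) implies (2) is known, even for $\C_\alpha(M)^G$ with arbitrary $\alpha$
\cite{Kang}. By Lemma \ref{mono}, (2) implies (3).
We assume that a Sylow $p$-subgroup $P$ is not cyclic, and show that (3) fails.

Let $\Omega$ be the disjoint union of the sets $G/H$, where $H$ runs over the
subgroups of index divisible by $p$.
Let $\F_p^\Omega$ be the module of functions on $\Omega$, and let $A$ be its
quotient by the constants. We have a central extension
\begin{equation} \label{ext}
1\longrightarrow\F_p\longrightarrow\F_p^\Omega\rtimes G
\longrightarrow A\rtimes G\longrightarrow1 .
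\end{equation}
The commutator of lifts is a pairing $f_0$ on $A\rtimes G$ with values in $\F_p$.
If commuting elements $x,y$ have lifts $(v,s)$ and $(w,t)$, then $f_0(x,y)$ is
the constant function
$$f_0(x,y)=(s-1)w-(t-1)v .$$
If $\langle s,t\rangle$ has index divisible by $p$, it fixes a point of $\Omega$.
Evaluating at that point, we find that
\begin{equation} \label{support}
f_0(x,y)=0\quad\mbox{unless $\langle s,t\rangle$ contains a Sylow $p$-subgroup
of $G$.}
\end{equation}

Every orbit of $P$ on $\Omega$ has length divisible by $p$.
So the constant function 1 has sum zero on each orbit, and
\begin{equation} \label{one}
1\in\sum_{g\in P}(g-1)\F_p^\Omega .
\end{equation}

Suppose first that $P$ is not generated by two commuting elements.
This is the case covered by Barge's theorem, and the argument is short.
By (\ref{support}), $f_0=0$.
So the class of (\ref{ext}) in $H^2(A\rtimes G,\C^\times)$ vanishes on all
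abelian subgroups.
It is non-zero, because the central subgroup $\F_p$ lies in the commutator
subgroup by (\ref{one}).
By \cite{Bogomolov}, $\C(A\rtimes G)$ is not retract rational.

Now suppose that $P=\langle s,t\rangle$ is abelian.
We apply the line test to $\Gamma=A^3\rtimes G$.
Pulling back $f_0$ by the three projections $\Gamma\to A\rtimes G$, we get a
pairing $f$ on $\Gamma$ with values in $\F_p^3$.

We check that $f(x,Z(x))$ has dimension at most one.
Write bars for images in $G$.
Since $P$ is not cyclic, (\ref{support}) shows that $f(x,\cdot)$ kills
$Z(x)\cap A^3$. It also kills $x$.
So it factors through $\overline{Z(x)}/\langle\bar x\rangle$.
If $f(x,y)\neq0$ for some $y$, then $\langle\bar x,\bar y\rangle$ contains a
Sylow $p$-subgroup of $G$.
Hence $\overline{Z(x)}/\langle\bar x\rangle$ has a cyclic Sylow $p$-subgroup,
and its image in $\F_p^3$ is cyclic.

Next we find a relation.
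Let $e_i$ be the endomorphism of $\Gamma$ which replaces the $i$-th component in
$A^3$ by zero. The $e_i$ are commuting idempotents, so
$$\varepsilon=(1-e_{1*})(1-e_{2*})(1-e_{3*})$$
is an idempotent operator on $H_2(\Gamma,\Z)$.
The same expression kills $H_q(A^3,\Z)=\bigwedge^q(A^3)$ for $q\leq2$.
So $\varepsilon$ acts as zero on the terms $H_{2-q}(G,H_q(A^3,\Z))$ of the
Hochschild--Serre spectral sequence, and is nilpotent on $H_2(\Gamma,\Z)$.
Being idempotent, it is zero.

The elements $s-1$ and $t-1$ generate the augmentation ideal of $\F_p[P]$.
By (\ref{one}), there are $v,w\in\F_p^\Omega$ with $(s-1)w-(t-1)v=1$.
Then $x=((v,v,v),s)$ and $y=((w,w,w),t)$ define commuting elements of $\Gamma$.
For $I\subset\{1,2,3\}$ put $e_I=\prod_{i\in I}e_i$.
The identity $\varepsilon\{x,y\}=0$ reads
$$\sum_{I}(-1)^{|I|}\{e_Ix,e_Iy\}=0 .$$

The $i$-th coordinate of $f(e_Ix,e_Iy)$ is 0 for $i\in I$ and 1 for $i\notin I$.
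So only the term $I=\emptyset$ has a non-zero value in the line spanned by
$(1,1,1)$.
By the line test, $\C(A^3\rtimes G)$ is not retract rational.
\end{pf}

In particular $A_4$ and $A_5$ have purely monomial actions with negative
solutions over $\C$, although all their multiplicative invariant fields have
trivial unramified Brauer group.

A retraction is defined over a finitely generated field, and in characteristic
zero such a field embeds in $\C$.
Hence the negative solutions for $\C(\Gamma)$ and $\C(M)^G$ in this paper remain
negative over every field of characteristic zero.

\end{document}
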